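\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,microtype}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\hit}{\textsc{Hitting}}
\newcommand{\Eval}{\mathrm{Eval}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\brk}{brk}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\title{From Hitting Formulas to Signed Sums of Boxes:\\ A Log-Rank Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
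\begin{document}
\maketitle

\begin{abstract}
A hitting formula describes a sum of disjoint subcubes, and by a theorem of Yannakakis such a sum can be evaluated with little communication. If the subcubes may overlap and carry arbitrary real coefficients, the same question becomes a case of the log-rank conjecture. We prove this case.

Fix $m$ subcubes, or more generally $m$ axis-parallel boxes, in any dimension. Alice holds a point, and Bob holds a function in the real span of the boxes that is $0/1$-valued everywhere. We show that they can evaluate the function deterministically with $O(\log^{17}m)$ bits. The bound depends on neither the dimension nor the coefficients. It extends both Yannakakis's bound for disjoint subcubes and the log-rank theorem for AND-functions of Knop, Lovett, McGuire and Yuan, with larger exponents.

It follows that the deterministic communication complexity of every Boolean matrix is polynomially related to the logarithm of a rank-like quantity, which we call its box rank. On the way we prove the log-rank conjecture for matrices whose rows, written in a basis of columns, are closed under AND, OR or majority. With solution sets of $2$-CNFs in place of subcubes, our main theorem would be equivalent to the full conjecture, which we do not resolve.
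\end{abstract}

\tableofcontents

\section{Introduction}

The log-rank conjecture of Lov\'asz and Saks \cite{LS88} asserts that a Boolean matrix of real rank $r$ has deterministic communication complexity $(\log r)^{O(1)}$. It is a question about cancellation. A protocol writes the matrix as a sum of disjoint rectangles, whereas a rank decomposition may use overlapping terms of both signs. The best general bounds that we know of are about $\sqrt r$ \cite{Lov16,ST24}, and the conjecture has been verified for only a few classes of matrices.

The same contrast appears in proof complexity, with subcubes in place of rectangles. A hitting formula is a CNF whose clauses are falsified on pairwise disjoint subcubes. Filmus, Hirsch, Riazanov, Smal and Vinyals \cite{FHRSV24} turned such formulas into the proof system {\hit}, and showed that a partition of the cube into $m$ subcubes is refined by a decision tree of size $2^{O(\log^3m)}$. Braulov, Filmus and Smal \cite{BFS26} then allowed the subcubes to carry signs. The resulting system is equivalent to unary Nullstellensatz with dual variables, and it is exponentially stronger than {\hit}.

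We ask what cancellation can achieve when the signed sum has to be a \emph{Boolean function}. Chattopadhyay, Dahiya and Lovett \cite{CDL25} call the least number of terms in such a sum the \emph{generalized sparsity} of the function. They show that monotone functions of small generalized sparsity have small decision trees, and they point out that the sink function of \cite{CMS20} rules this out in general.

Small sums need not even give small DNFs. Let $s$ be the function that tests whether a tournament on $t$ vertices has a sink. It is a sum of $t$ disjoint subcubes. A subcube on which $s=0$ must fix an outgoing edge at every vertex, so every DNF for $1-s$ has $\Omega(2^t)$ terms. The parity $s+s'-2ss'$ of two copies is therefore a signed sum of $t^2+2t$ subcubes, although both it and its complement need exponentially large DNFs.

Thus a signed sum cannot be converted into a small partition of the same cube. One may still hope for a short protocol, since a combination of $m$ subcubes has rank at most $m$ under every partition of the variables. To our knowledge, two other cases were known.
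\begin{itemize}
\item If the subcubes are disjoint and all coefficients are $1$, then $O(\log^2m)$ bits suffice \cite{Yan91}. This allows negated variables but no cancellation.
\item An AND-function $f(x\wedge y)$ on $n$ pairs of bits has rank equal to the number $m$ of monomials of $f$ \cite{BW01}. Knop, Lovett, McGuire and Yuan \cite{KLMY21} showed that $O(\log^5m\cdot\log n)$ bits suffice. This allows cancellation but no negated variables.
\end{itemize}
We allow both, and we replace subcubes by arbitrary boxes. Moreover, we need structure on only one player's side. Table~\ref{tab:results} summarizes the results.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
The columns are & Communication & Reference\\
\hline
sums of disjoint subcubes, out of $m$ fixed ones & $O(\log^2m)$ & \cite{Yan91}\\
those of an AND-function of rank $m$ & $O(\log^5m\cdot\log n)$ & \cite{KLMY21}\\
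affine on an AND-closed subset of $\{0,1\}^m$ & $O(\log^9m)$ & Theorem~\ref{th:closed}\\
in the span of $m$ subcubes or boxes & $O(\log^{17}m)$ & Theorem~\ref{th:main}\\
in the span of $m$ solution sets of $2$-CNFs & the full conjecture & Proposition~\ref{prop:2cnf}\\
\hline
\end{tabular}
\caption{Bounds for Boolean matrices under hypotheses on the columns.}
\label{tab:results}
\end{table}

\subsection{Our results and methods}

\subsubsection{The log-rank conjecture for boxes}

Our main result is Theorem~\ref{th:main}. \emph{Fix $m$ boxes in $[N]^n$. If Alice holds a point and Bob holds a Boolean function on $[N]^n$ in the real span of the boxes, then they can evaluate the function with $O(\log^{17}m)$ bits, whatever $n$ and $N$ are.}

In particular, a function of generalized sparsity $m$ has polylogarithmic communication complexity under every partition of its variables. So does the falsified clause search problem of a CNF that has a small partition of the cube into signed sums of falsifying subcubes (Corollary~\ref{cor:search}).

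Since the dimension is unrestricted, the theorem says something about all Boolean matrices. Let the \emph{box rank} of a matrix be the least number of boxes for which it occurs inside the problem above. Its logarithm determines deterministic communication complexity up to a polynomial (Corollary~\ref{cor:brk}). To prove the log-rank conjecture it thus suffices to extend a low-rank matrix to one spanned by few boxes, and the extension may use any amount of cancellation.

\subsubsection{Rows closed under AND}

Choose a basis among the columns of a Boolean matrix of rank $r$. The rows become a set $\cA\subseteq\{0,1\}^r$, and the columns become linear functions that are $0/1$-valued on $\cA$. We show that if $\cA$ is closed under coordinatewise AND, then every such function has a decision list of width $O(\log^7r)$ on $\cA$ (Theorem~\ref{th:list}).

The proof finds a short conjunction that makes a noticeable fraction of the relevant coordinates vanish. If there were none, we could build from a random sample of coordinates a Boolean function of low degree and high sensitivity, contradicting Nisan and Szegedy \cite{NS94}. The idea of deriving a contradiction from an OR-like restriction of a sparse polynomial comes from \cite{KLMY21}. In our setting the terms of the resulting function are arbitrary monotone functions rather than monomials, and we control them by counting pivotal elements.

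Decision lists over a common family of rules give large monochromatic rectangles, much as in the analysis of $\mathsf{P}^{\mathsf{NP}}$ protocols \cite{IW10}. The argument of Nisan and Wigderson \cite{NW95} then gives a protocol.

\subsubsection{From boxes to AND-closed sets}

The incidence vectors of points with respect to boxes are not closed under AND, and a Boolean combination of boxes need not stay Boolean on their closure. We repair this in two steps. First, we use the identity $f^2=f$ to show that only $m^{O(1)}$ coordinates cause the problem, however large the dimension is. Second, we reverse each of these coordinates at random and expand the boxes into orthants. The expansion has exponentially many terms, but only $2^{O(\log^2m)}$ of them matter on half of the rows and on all points below them. Discarding the other half is harmless, because we are looking only for one large monochromatic rectangle.

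\subsection{Further research}

\paragraph{The affine case.} Theorem~\ref{th:closed} covers the solution sets of Horn formulas, dual Horn formulas and $2$-CNFs. These are three of the four nontrivial classes of Schaefer \cite{Sch78}. The fourth consists of the affine subspaces over $\mathbb F_2$, and this case contains the log-rank conjecture for XOR functions. Our argument does not apply to it.

\paragraph{The exponent.} We have not tried to optimize the exponent $17$. It cannot be reduced below $2$ (Section~\ref{sec:brk}). Can signed sums of subcubes require more than $\log^{2+o(1)}m$ bits?

\paragraph{Other domains.} The reduction in Section~\ref{sec:boxes} uses the product structure of the grid. Does the theorem hold on the symmetric group, with partial permutations in place of subcubes?

\section{Basic definitions}

\subsection{Basic notation}

Logarithms are to base $2$, and $m\ge2$ throughout. We write $[P]$ for the truth value of a statement $P$, and we identify a set with its indicator function. A function is \emph{Boolean} if all its values are $0$ or $1$. The \emph{degree} of a real function on $\{0,1\}^k$ is that of its multilinear polynomial.

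The deterministic communication complexity of a Boolean matrix $M$ is denoted by $\D(M)$; see \cite{KN97}. Submatrices may repeat rows and columns. The \emph{density} of a rectangle in a matrix is the fraction of the entries that it contains.

A \emph{decision list} of width $w$ is a sequence of conjunctions of at most $w$ literals, each with an output bit. Its value at a point is the output of the first conjunction that the point satisfies.

\subsection{Evaluation problems}

A \emph{box} in $[N]^n$ is a product $B=B_1\times\dots\times B_n$ of nonempty intervals of $[N]=\{1,\dots,N\}$. For $N=2$ the boxes are the subcubes. Finitely many boxes in $\mathbb R^n$ cut each axis into finitely many pieces, so our results apply to them as well.

\begin{definition}
For a family $\cB$ of boxes in $[N]^n$, the matrix $\Eval(\cB)$ has a row for every $x\in[N]^n$ and a column for every Boolean function $f$ on $[N]^n$ in the real span of $\cB$. Its entries are $f(x)$.
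\end{definition}

\begin{definition}
For $\cA\subseteq\{0,1\}^m$, the matrix $\Eval(\cA)$ has a row for every $a\in\cA$ and a column for every Boolean function on $\cA$ of the form $f(a)=c_0+\sum_ic_ia_i$ with real $c_i$. Its entries are $f(a)$. The set $\cA$ is \emph{AND-closed} if it contains the coordinatewise AND of any two of its elements.
\end{definition}

These matrices have rank at most $|\cB|$ and $m+1$, respectively. Every Boolean matrix of rank $r$ is a submatrix of $\Eval(\cA)$ for some $\cA\subseteq\{0,1\}^r$.

\subsection{Two known results}

\begin{theorem}[\cite{NS94}]\label{th:ns}
If a Boolean function $g$ on $\{0,1\}^s$ differs from $g(0)$ at all $s$ unit vectors, then $s\le2\deg(g)^2$.
\end{theorem}

\begin{theorem}[\cite{NW95}]\label{th:nw}
Let $M$ be a Boolean matrix of rank at most $r$, where $r\ge2$. If every submatrix of $M$ has a monochromatic rectangle of density at least $2^{-c}$, then $\D(M)=O((c+\log r)\log r)$.
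\end{theorem}

The second theorem is often stated with a hypothesis on all low-rank matrices. We recall the proof to show that submatrices are enough.

\begin{proof}
Remove repeated rows and columns, leaving at most $2^{2r}$ entries. Suppose the current submatrix has rank $\rho>4$, and take a monochromatic rectangle in it of density at least $2^{-c}$. Subtract the value of the rectangle from every entry. The rectangle becomes a zero block, so the ranks of its row strip and its column strip now add up to at most $\rho+1$. Hence one of the strips has rank at most $(\rho+3)/2$ in the original matrix.

The corresponding player says whether the input lies in that strip. A positive answer at least halves $\rho-3$, and a negative answer removes at least a $2^{-c}$ fraction of the entries. Once $\rho\le4$, a constant number of bits suffices. Every path has $O(\log r)$ positive answers and $O(r2^c)$ negative ones, so the protocol has $(r2^c)^{O(\log r)}$ leaves. A protocol with $L$ leaves can be balanced to depth $O(\log L)$ \cite{KN97}.
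\end{proof}

\section{AND-closed sets have narrow decision lists}\label{sec:list}

\begin{theorem}\label{th:list}
Let $\cA\subseteq\{0,1\}^m$ be AND-closed, and let $f(a)=c_0+\sum_ic_ia_i$ be Boolean on $\cA$. For every nonempty $U\subseteq\cA$ there is a conjunction of $O(\log^7m)$ literals that is satisfied by some element of $U$, and such that $f$ is constant on the elements of $U$ that satisfy it. Consequently, $f$ is computed on $\cA$ by a decision list of width $O(\log^7m)$.
\end{theorem}

Throughout this section we use the parameters
\[
\ell=\lceil\log(m+1)\rceil+3,\qquad k=24\ell^3,\qquad \delta=\frac1{8k}.
\]

\subsection{Active sets and cells}

Fix a nonempty $U\subseteq\cA$, and let $R_i=\{a\in U\mid a_i=1\}$. For nonempty $R\subseteq U$, let $c(R)$ be the sum of the $c_i$ with $R_i=R$, to which we add $c_0$ when $R=U$. Call $R$ \emph{active} if $\emptyset\ne R\ne U$ and $c(R)\ne0$. There are at most $m$ active sets, and if there are none, then $f$ is constant on $U$.

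Let $\cR$ consist of the active sets together with $\emptyset$. Put $c(\emptyset)=-c(U)-\sum_{R\text{ active}}c(R)$, and for $X\subseteq U$ define
\begin{equation}\label{eq:F}
F(X)=c(U)+\sum_{R\in\cR}c(R)\,[X\subseteq R].
\end{equation}

\begin{lemma}\label{lem:F}
The function $F$ is Boolean. If $T$ is an inclusion-maximal active set, then $F(T)\ne F(U)$.
\end{lemma}
\begin{proof}
We chose $c(\emptyset)$ so that $F(\emptyset)=0$. For nonempty $X$, the AND of all elements of $X$ lies in $\cA$, and its $i$th coordinate is $[X\subseteq R_i]$. Hence $F(X)$ is the value of $f$ at this point. Finally, $F(U)=c(U)$ and $F(T)=c(U)+c(T)$.
\end{proof}

This is the only place where we use that $\cA$ is AND-closed.

A \emph{cell of order $j$} is a set $(T_1\cap\dots\cap T_j)\setminus R$, where $T_1,\dots,T_j$ are active and $R\in\cR$. For $j=0$ the intersection is $U$. Such a cell consists of the elements of $U$ that satisfy a conjunction of at most $j+1$ literals.

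\begin{lemma}\label{lem:cell}
If there is an active set, then some nonempty cell of order at most $5k$ is disjoint from at least a $\delta$ fraction of the active sets.
\end{lemma}

We first derive the theorem from the lemma.

\begin{proof}[Proof of Theorem~\ref{th:list}]
While there is an active set, replace $U$ by the cell $W$ given by Lemma~\ref{lem:cell}. The coefficient of a nonempty proper subset $R'$ of $W$ is the sum of $c(R)$ over the old active sets $R$ with $R\cap W=R'$. So every new active set is the trace of an old one that meets $W$, and their number is at most $1-\delta$ times the old number.

After $O(\delta^{-1}\log m)$ rounds there are no active sets, and $f$ is constant on the current nonempty set. Each round adds at most $5k+1$ literals, which gives $O(k^2\log m)=O(\log^7m)$ in total. To obtain a decision list, apply the first statement repeatedly to the set of points not yet covered.
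\end{proof}

\subsection{Narrow monotone CNFs under sparse restrictions}

We need an elementary analogue of the switching lemma \cite{Has86}, for restrictions that assign only zeros. For a function $h$ and a set $\Lambda$ of its variables, let $h_\Lambda$ be obtained by setting all other variables to $0$.

\begin{lemma}\label{lem:switch}
Let $h$ be a monotone CNF whose clauses have at most $\ell$ variables. Let $\Lambda$ contain each variable independently with probability $p=1/(6\ell)$. Then $\Pr[\deg h_\Lambda\ge\ell]\le2^{-\ell}$.
\end{lemma}
\begin{proof}
Put $\|q\|=2^{\deg q}$ for a nonzero polynomial $q$, and $\|0\|=0$. Then $\|q+q'\|\le\|q\|+\|q'\|$. By Markov's inequality it suffices to prove $\E\|h_\Lambda\|\le1$. We do so by induction on the number of variables.

The bound is clear if $h$ is constant. Otherwise take a clause $C$, which is nonempty. For $J\subseteq C$, let $h^J$ be obtained by setting the variables in $J$ to $1$ and those in $C\setminus J$ to $0$. The induction hypothesis applies to $h^J$, and $h^\emptyset=0$. If $\Lambda\cap C=I$, then
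\[
h_\Lambda=\sum_{\emptyset\ne J\subseteq I}\ \prod_{v\in J}z_v\prod_{v\in I\setminus J}(1-z_v)\cdot(h^J)_{\Lambda\setminus C}.
\]
The sum is empty for $I=\emptyset$, and it has fewer than $2^{|I|}$ terms in general. Since $\Lambda\setminus C$ is independent of $\Lambda\cap C$,
\[
\E\|h_\Lambda\|\le\sum_{\emptyset\ne I\subseteq C}p^{|I|}\cdot2^{|I|}\cdot2^{|I|}\le(1+4p)^\ell-1\le e^{2/3}-1<1.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cell}}

Suppose that the lemma fails. Assign to every active set a maximal active set containing it. Let $\nu$ be the distribution of the maximal set assigned to a uniformly random active set. Enlarging a set can only make it meet more cells, so
\begin{equation}\label{eq:cell}
\Pr_{T\sim\nu}[T\cap W=\emptyset]<\delta\qquad\text{for every nonempty cell $W$ of order at most $5k$.}
\end{equation}

Given samples $T_j$ from $\nu$, a set $J$ of indices and $R\in\cR$, put
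\[
h_R(J)=\Bigl[\,\bigcap_{j\in J}T_j\subseteq R\Bigr].
\]
This is a monotone function of $J$. We write $J+j$ and $J-j$ for adding and removing an index. Applying \eqref{eq:cell} to $W=\bigcap_{j\in J}T_j\setminus R$ gives the following property.
\begin{itemize}
\item[$(*)$] Fix the samples indexed by $J$, where $|J|\le5k$ and $h_R(J)=0$. For a fresh sample $T_j$, we have $h_R(J+j)=1$ with probability less than $\delta$.
\end{itemize}

\begin{claim}\label{cl:narrow}
There is a choice of $T_1,\dots,T_k$ in the support of $\nu$ such that every $h_R$, as a function on the subsets of $[k]$, is a monotone CNF whose clauses have fewer than $\ell$ variables.
\end{claim}

\begin{proof}
Draw $T_1,\dots,T_k$ independently from $\nu$. Fix $R\in\cR$ and write $h=h_R$. Call a pair $(B,I)$ of disjoint index sets with $|I|=\ell$ a \emph{witness} if
\begin{itemize}
\item[(a)] $h(B)=0$, and $h(B+j)=1$ for all $j\in I$;
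\item[(b)] for every $b\in B$ there is $j(b)\in I$ with $h(B-b+j(b))=0$.
\end{itemize}

The function $h$ is the conjunction, over the maximal sets $J$ with $h(J)=0$, of the clauses $\bigvee_{j\notin J}z_j$. Suppose that one of these clauses has at least $\ell$ variables. Let $I$ consist of $\ell$ of them, and let $B\subseteq J$ be minimal subject to $h(B+j)=1$ for all $j\in I$. Then $(B,I)$ is a witness. So it suffices to show that with positive probability no $h_R$ has a witness.

Let $p_s$ be the probability that a fixed pair with $|B|=s$ is a witness, where $0\le s\le k-\ell$. To bound it, consider a separate experiment with independent samples indexed by disjoint sets $A$ and $I$, where $|A|=s+4k$ and $|I|=\ell$. Let $\mathcal E$ be the event that $h(A)=0$ and $h(A+j)=1$ for all $j\in I$. Conditioning on the samples in $A$ and using $(*)$ gives
\begin{equation}\label{eq:upper}
\Pr[\mathcal E]\le\delta^\ell.
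\end{equation}
Define the set of pivotal indices
\[
\mathrm{Piv}=\{b\in A\mid h(A-b+j)=0\text{ for some }j\in I\}.
\]

Fix $B\subseteq A$ of size $s$, and fix samples on $B\cup I$ for which $(B,I)$ is a witness. Then $h$ vanishes on the $s+1$ sets $B$ and $B-b+j(b)$, for $b\in B$. Reveal the $4k$ samples in $A\setminus B$ one at a time, adding each new index to all these sets. Their sizes never exceed $5k$. By $(*)$, as long as $h$ vanishes on all of them, the next step changes this with probability at most $(s+1)\delta\le1/8$. Since $1-t\ge4^{-t}$ for $0\le t\le1/2$, the function $h$ still vanishes on all of them at the end with probability at least
\[
\bigl(1-(s+1)\delta\bigr)^{4k}\ge4^{-4k\delta(s+1)}=2^{-(s+1)}.
\]

Suppose this happens. Then $h(A)=0$, and $h(A+j)\ge h(B+j)=1$ for all $j\in I$, so $\mathcal E$ holds. Every $b\in B$ is pivotal, because $h(A-b+j(b))=0$. No $b\in A\setminus B$ is pivotal, because $A-b+j$ contains $B+j$. Hence
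\[
\Pr[\mathcal E\text{ and }\mathrm{Piv}=B]\ge2^{-(s+1)}p_s.
\]
These events are disjoint for different $B$. Together with \eqref{eq:upper}, this gives
\[
p_s\le2^{s+1}\delta^\ell\Big/\binom{s+4k}{s}.
\]

Now $\binom ks\le4^{-s}\binom{s+4k}s$. So the expected number of witnesses for $h$ among $T_1,\dots,T_k$ is at most
\[
\sum_s\binom k\ell\binom ksp_s\le(k\delta)^\ell\sum_{s\ge0}2^{s+1}4^{-s}=4\cdot8^{-\ell}.
\]
There are at most $m+1\le2^\ell/8$ choices of $R$, so the expected total number of witnesses is less than $1$.
\end{proof}

Fix $T_1,\dots,T_k$ as in the claim, and define, for $J\subseteq[k]$,
\[
g(J)=F\Bigl(\bigcap_{j\in J}T_j\Bigr)=c(U)+\sum_{R\in\cR}c(R)\,h_R(J).
\]
By Lemma~\ref{lem:F}, the function $g$ is Boolean and $g(\{j\})\ne g(\emptyset)$ for every $j$.

Choose $\Lambda\subseteq[k]$ as in Lemma~\ref{lem:switch}. The probability that some $(h_R)_\Lambda$ has degree at least $\ell$ is at most $(m+1)2^{-\ell}\le1/8$. The size of $\Lambda$ has mean $4\ell^2$ and variance at most $4\ell^2$, so $\Pr[|\Lambda|<2\ell^2]\le1/\ell^2\le1/16$ by Chebyshev's inequality. Hence there is a set $\Lambda$ with $|\Lambda|\ge2\ell^2$ and $\deg g_\Lambda<\ell$. This contradicts Theorem~\ref{th:ns}. \qed

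\section{From decision lists to protocols}\label{sec:protocols}

Theorem~\ref{th:list} gives a different decision list for each column, and Bob cannot afford to describe his list. What we use is that all the lists draw their rules from one small family.

\begin{lemma}\label{lem:rect}
Let $M$ be a Boolean matrix, and let $\cF$ be a family of sets of its rows. Suppose that for every column $f$ and every nonempty set $U$ of rows there is $S\in\cF$ such that $S\cap U$ is nonempty and $f$ is constant on it. Then every submatrix of $M$ has a monochromatic rectangle of density at least $1/(4|\cF|^2)$.
\end{lemma}
\begin{proof}
Let the submatrix have $t$ rows, counted with multiplicity. While some $S\in\cF$ contains at least one but fewer than $t/(2|\cF|)$ of the remaining rows, delete those rows. Each $S$ is used at most once, so fewer than half of the rows are deleted. Let $U$ be the set of remaining rows.

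For each column $f$ of the submatrix, choose $S_f\in\cF$ as in the hypothesis, and let $b_f$ be the value of $f$ on $S_f\cap U$. At least a $1/(2|\cF|)$ fraction of the columns share the same pair $(S,b)$. Since $S\cap U$ is nonempty, it contains at least $t/(2|\cF|)$ rows. These rows and columns form the required rectangle.
\end{proof}

\begin{corollary}\label{cor:rect}
If $\cA\subseteq\{0,1\}^m$ is AND-closed, then every submatrix of $\Eval(\cA)$ has a monochromatic rectangle of density $2^{-O(\log^8m)}$.
\end{corollary}
\begin{proof}
There are at most $(2m+1)^w$ conjunctions of at most $w$ literals. Apply Lemma~\ref{lem:rect} to them, with $w=O(\log^7m)$ from Theorem~\ref{th:list}.
\end{proof}

\begin{theorem}\label{th:closed}
If $\cA\subseteq\{0,1\}^m$ is closed under coordinatewise AND, under coordinatewise OR, or under coordinatewise majority of three elements, then $\D(\Eval(\cA))=O(\log^9m)$.

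In particular, a Boolean matrix of rank $r\ge2$ has communication complexity $O(\log^9r)$ if its rows, restricted to some basis of columns, form such a set.
\end{theorem}
\begin{proof}
For AND, combine Corollary~\ref{cor:rect} with Theorem~\ref{th:nw}. Complementing coordinates preserves affine functions, so it does not change the matrix. If $\cA$ is closed under OR, complement all coordinates. If $\cA$ is closed under majority, complement coordinates so that $0\in\cA$, and note that $a\wedge a'=\mathrm{maj}(a,a',0)$.
\end{proof}

For an AND-function of rank $r$, the values of its $r$ monomials at Alice's input form an AND-closed set. So the theorem also gives a bound for AND-functions without the factor $\log n$.

\section{The log-rank conjecture holds for boxes}\label{sec:boxes}

\begin{theorem}\label{th:main}
For every family $\cB$ of $m$ boxes in $[N]^n$ we have $\D(\Eval(\cB))=O(\log^{17}m)$. The implied constant is absolute.
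\end{theorem}

Let $\cB=\{B^1,\dots,B^m\}$ and $\lambda=\lceil2\log m\rceil$. Let $\cP$ be the family of all nonempty intersections $B^i\cap B^j$, where $i=j$ is allowed. It consists of at most $m^2$ boxes.

\subsection{Only few coordinates are exceptional}

\begin{lemma}\label{lem:split}
There is a partition $[n]=V_0\sqcup V_1$ with $|V_0|\le\lambda m^4$ such that for all $E,E'\in\cP$ the set
\[
\Delta(E,E')=\{v\in V_1\mid E_v\not\subseteq E'_v\}
\]
is either empty or has more than $\lambda$ elements.
\end{lemma}
\begin{proof}
Start with $V_1=[n]$. While some $\Delta(E,E')$ has between $1$ and $\lambda$ elements, move them to $V_0$. That set is empty from then on, so each ordered pair is used at most once.
\end{proof}

Fix this partition. Write points as $(y,z)\in[N]^{V_0}\times[N]^{V_1}$ and boxes as $E=E^{(0)}\times E^{(1)}$. In particular, write $B^i=Y^i\times Z^i$.

The next lemma says that on $V_1$ we may replace a point by an arbitrary nonempty set of points. For every column $f$ fix a representation $f=\sum_ic_iB^i$. For $y\in[N]^{V_0}$ and nonempty $Z\subseteq[N]^{V_1}$, define
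\[
\hat f(y,Z)=\sum_{i=1}^mc_i\,[y\in Y^i]\,[Z\subseteq Z^i].
\]
Thus $\hat f(y,\{z\})=f(y,z)$.

\begin{lemma}\label{lem:hat}
The function $\hat f$ is Boolean.
\end{lemma}
\begin{proof}
We first show that the distinct boxes among $E^{(1)}$, for $E\in\cP$, have linearly independent indicators. Suppose that a nontrivial combination vanishes, and let $G$ be inclusion-maximal among the boxes with a nonzero coefficient. Any other such box $G'$ fails to contain $G$. By Lemma~\ref{lem:split}, there are then more than $\lambda$ coordinates $v\in V_1$ with $G_v\not\subseteq G'_v$.

In each of these coordinates an endpoint of $G_v$ lies outside the interval $G'_v$. Choose a random corner of $G$ by picking an endpoint independently in every coordinate. It lies in $G'$ with probability less than $2^{-\lambda}\le m^{-2}$. So some corner of $G$ lies in none of the other boxes, and the combination is nonzero there. This is a contradiction.

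Now expand $f^2-f=\sum_{E\in\cP}d_EE$, where
\[
d_E=\sum_{(i,j)\colon B^i\cap B^j=E}c_ic_j-\sum_{i\colon B^i=E}c_i.
\]
Fix $y$, and let $q_G=\sum_{E\colon E^{(1)}=G}d_E\,[y\in E^{(0)}]$. Since $f$ is Boolean, $\sum_Gq_G\,[z\in G]=0$ for all $z$. By linear independence, every $q_G$ is zero.

The same expansion is valid for $\hat f$. Indeed, the product of the $i$th and $j$th terms of $\hat f$ is $c_ic_j[y\in Y^i\cap Y^j][Z\subseteq Z^i\cap Z^j]$, and this vanishes when $B^i\cap B^j=\emptyset$ because $Z$ is nonempty. Therefore
\[
\hat f(y,Z)^2-\hat f(y,Z)=\sum_Gq_G\,[Z\subseteq G]=0.\qedhere
\]
\end{proof}

\subsection{Orienting the exceptional coordinates}

\emph{Reversing} a coordinate means applying the map $t\mapsto N+1-t$ to it. This takes boxes to boxes and affects neither the matrix nor the two lemmas above.

Write $Y^i=\prod_{v\in V_0}[\alpha_{iv},\beta_{iv}]$. Call $y\in[N]^{V_0}$ \emph{good} if for every $i$ at least one of the following holds:
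\begin{itemize}
\item $y_v<\alpha_{iv}$ for some $v\in V_0$;
\item $y_v>\beta_{iv}$ for at most $\lambda$ coordinates $v\in V_0$.
\end{itemize}
A row $(y,z)$ is good if $y$ is good.

\begin{lemma}\label{lem:orient}
For every multiset of rows, we can reverse some coordinates in $V_0$ so that at least half of these rows are good.
\end{lemma}
\begin{proof}
Reverse each coordinate independently with probability $1/2$. Fix $y$ and $i$. The set of coordinates in which $y$ lies outside the corresponding interval of $Y^i$ does not depend on the reversals. Both conditions fail only if this set has more than $\lambda$ elements and $y$ lies above the interval in every one of them. This has probability at most $2^{-\lambda-1}$.

So each row fails to be good with probability at most $m2^{-\lambda-1}\le1/2$, and the lemma follows by averaging.
\end{proof}

\begin{lemma}\label{lem:embed}
For any choice of reversals, the good rows of $\Eval(\cB)$ form a submatrix of $\Eval(\cA)$ for some AND-closed set $\cA\subseteq\{0,1\}^{m'}$ with $m'=2^{O(\log^2m)}$.
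\end{lemma}
\begin{proof}
For $i\in[m]$ and $I\subseteq V_0$ define the orthant
\[
O_{i,I}=\{y\mid y_v\ge\alpha_{iv}\text{ for all }v\in V_0,\text{ and }y_v>\beta_{iv}\text{ for all }v\in I\}.
\]
Expanding the product $\prod_v\bigl([y_v\ge\alpha_{iv}]-[y_v>\beta_{iv}]\bigr)$ gives
\begin{equation}\label{eq:orthants}
[y\in Y^i]=\sum_{I\subseteq V_0}(-1)^{|I|}\,[y\in O_{i,I}].
\end{equation}
A point is good exactly when it lies in no $O_{i,I}$ with $|I|>\lambda$. So for good points only the terms with $|I|\le\lambda$ contribute to \eqref{eq:orthants}. Since orthants are closed upwards, every point that is coordinatewise below a good point is also good.

For good $y$ and nonempty $Z\subseteq[N]^{V_1}$, let $\varphi(y,Z)$ be the vector with coordinates
\[
\varphi_{i,I}(y,Z)=[y\in O_{i,I}]\,[Z\subseteq Z^i],\qquad i\in[m],\quad I\subseteq V_0,\quad|I|\le\lambda.
\]
The number of coordinates is $m'\le m(|V_0|+1)^\lambda=2^{O(\log^2m)}$. Let $\cA$ be the set of all these vectors. It is AND-closed, because the coordinatewise minimum of good points is good and
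\[
\varphi(y,Z)\wedge\varphi(y',Z')=\varphi\bigl(\min(y,y'),\,Z\cup Z'\bigr).
\]

Map a good row $(y,z)$ to $\varphi(y,\{z\})$. Map a column $f=\sum_ic_iB^i$ to the linear function
\[
a\longmapsto\sum_{i,I}(-1)^{|I|}c_i\,a_{i,I}.
\]
By \eqref{eq:orthants}, its value at $\varphi(y,Z)$ is $\hat f(y,Z)$. So it is Boolean on $\cA$ by Lemma~\ref{lem:hat}, and its value at $\varphi(y,\{z\})$ is $f(y,z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Take any submatrix of $\Eval(\cB)$. By Lemma~\ref{lem:orient}, after suitable reversals at least half of its rows are good. By Lemma~\ref{lem:embed} and Corollary~\ref{cor:rect}, these rows contain a monochromatic rectangle of density $2^{-O(\log^8m')}=2^{-O(\log^{16}m)}$. Its density in the whole submatrix is at least half as large.

The reversals depend on the submatrix, but they serve only to find the rectangle. Since $\Eval(\cB)$ has rank at most $m$, Theorem~\ref{th:nw} gives $\D(\Eval(\cB))=O(\log^{17}m)$. \qed

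\section{Consequences}

\subsection{Signed sums and signed partitions}

\begin{corollary}\label{cor:two}
If $f\colon[N]^n\to\{0,1\}$ is a real linear combination of $m$ boxes, then its deterministic communication complexity is $O(\log^{17}m)$ under every partition of the coordinates between two players.
\end{corollary}
\begin{proof}
Fixing Bob's coordinates leaves a Boolean function of Alice's coordinates. It lies in the span of the projections of the $m$ boxes to her coordinates, so Theorem~\ref{th:main} applies.
\end{proof}

A \emph{signed partition refutation} of a CNF $\Phi$ assigns a Boolean function $f_C$ to every clause $C$ of $\Phi$. We require that $\sum_Cf_C=1$, and that each $f_C$ is a real linear combination of subcubes on which $C$ is false. The size of the refutation is the total number of subcubes. The {\hit} refutations of \cite{FHRSV24} are the case in which all coefficients are $1$.

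\begin{corollary}\label{cor:search}
If $\Phi$ has a signed partition refutation of size $m$, then under every partition of the variables two players can find a falsified clause with $O(\log^{18}m)$ bits.
\end{corollary}
\begin{proof}
At every input exactly one $f_C$ equals $1$, and the corresponding clause is falsified. For every set $\Gamma$ of clauses, $\sum_{C\in\Gamma}f_C$ is a Boolean combination of at most $m$ subcubes, so the players can evaluate it by Corollary~\ref{cor:two}. They run a binary search over the at most $m$ clauses with $f_C\ne0$.
\end{proof}

\subsection{Box rank characterizes deterministic communication}\label{sec:brk}

Let $M$ be a nonzero Boolean matrix. Its \emph{box rank} $\brk(M)$ is the least $m$ such that $M$ is a submatrix of $\Eval(\cB)$ for a family $\cB$ of $m$ boxes, in any dimension. Let $\chi_1(M)$ be the least number of rectangles that partition the ones of $M$.

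\begin{corollary}\label{cor:brk}
We have $\rank(M)\le\brk(M)\le\chi_1(M)$ and
\[
\log\brk(M)\le\D(M)\le O\bigl(\log^{17}(2\brk(M))\bigr).
\]
\end{corollary}
\begin{proof}
The inequality $\rank(M)\le\brk(M)$ is immediate, and the upper bound on $\D(M)$ is Theorem~\ref{th:main}. Since $\chi_1(M)\le2^{\D(M)}$, it remains to show that $\brk(M)\le\chi_1(M)$.

Let the rectangles $P_i\times Q_i$ partition the ones of $M$. Introduce a variable $u_i$ for every $i$, and a variable $u_{ij}$ for every $i<j$ with $P_i\cap P_j=\emptyset$. Let $B^i$ be the subcube given by $u_i=1$, by $u_{ij}=1$ for all such $j>i$, and by $u_{ji}=0$ for all such $j<i$.

Encode a row $x$ by setting both $u_i$ and $u_{ij}$ to $[x\in P_i]$. The resulting point lies in $B^i$ if and only if $x\in P_i$. Encode a column $y$ by $\sum_{i\colon y\in Q_i}B^i$. Rectangles that share a column have disjoint row sets, so the subcubes in this sum are disjoint. Hence the sum is Boolean on the whole cube, and its value at the encoding of $x$ is $M(x,y)$.
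\end{proof}

Thus the log-rank conjecture is equivalent to the statement that box rank is at most quasi-polynomial in rank. G\"o\"os, Pitassi and Watson \cite{GPW18} constructed matrices with $\D(M)\ge(\log\chi_1(M))^{2-o(1)}$. By the corollary, the exponent in Theorem~\ref{th:main} cannot be reduced below $2$.

\subsection{Clauses of width two}

A subcube is the solution set of a CNF whose clauses have width one. The next width already captures the whole conjecture. Note that here the $2$-CNFs define the spanning functions, whereas in Theorem~\ref{th:closed} a single $2$-CNF defines the set of rows.

\begin{proposition}\label{prop:2cnf}
The log-rank conjecture is equivalent to the following statement. For any $m$ solution sets of $2$-CNFs in $\{0,1\}^n$, the evaluation problem for the Boolean functions in their span has communication complexity $(\log m)^{O(1)}$, independently of $n$.
\end{proposition}
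\begin{proof}
The evaluation problem has rank at most $m$, so the conjecture implies the statement.

Conversely, let $M$ have $n$ rows, and let $g_1,\dots,g_r$ be a basis of its columns. Write $e_u$ for the $u$th unit vector. Put $S_0=\{0\}$ and $S_i=\{0\}\cup\{e_u\mid g_i(u)=1\}$. Each of these sets is defined by unit clauses together with the clauses $\bar x_u\vee\bar x_{u'}$ for $u\ne u'$.

If $\sum_ic_ig_i$ is a column of $M$, then $\sum_ic_i(S_i-S_0)$ takes the value of that column in row $u$ at the point $e_u$, and it vanishes at all other points. So it is Boolean, and $M$ is a submatrix of an evaluation problem with $m=r+1$.
\end{proof}

\end{document}
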